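# Hermitian-Yang-Mills approach to the stability and the volume of Fano manifolds with nef tangent bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the tangent bundle of a Fano manifold, and on its canonical extension, we study a system modelled on one of Demailly. It couples a determinantal equation for the mean curvature with a trace free Hermite-Einstein equation containing a friction term. When the tangent bundle is nef, we show that for a suitable Kähler class the solutions exist and are asymptotically Hermite-Einstein. It follows that a Fano $n$-fold with nef tangent bundle has degree at most $(n+1)^n$, with equality only for $\mathbb P^n$. If the Picard number is one, the tangent bundle is semistable and the Miyaoka-Yau inequality holds.

**Keywords.** Fano manifold, nef tangent bundle, Campana-Peternell conjecture, Hermite-Einstein equation, semistability, rational curve.

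**MSC Classification 2020.** 14J45, 32Q26, 53C07

## 1. Introduction

Let $X$ be a complex Fano manifold of dimension $n\ge2$ and Picard number $\rho$. Campana and Peternell [CaP91] conjectured that $T_X$ is nef only when $X$ is rational homogeneous. A rational homogeneous space carries a Kähler-Einstein metric, and this has three notable consequences. First, $T_X$ is semistable. Second, by Tian [Tia92], so is the *canonical extension*
$$0\to\mathcal O_X\to V_X\to T_X\to0,\tag{1.1}$$
that is, the Atiyah extension of $K_X^{-1}$. This gives the Miyaoka-Yau inequality
$$\big(2(n+1)c_2(X)-n\,c_1(X)^2\big)\cdot c_1(X)^{n-2}\ge0.\tag{1.2}$$
Third, by Fujita [Fuj18],
$$(-K_X)^n\le(n+1)^n.\tag{1.3}$$
The conjecture is known for $n\le5$ and for $\rho>n-5$ (see [Kan16], [Kan17]), and is open in general. One is thus led to ask whether these consequences can be reached directly.

**1.4. Basic question.** *Assume that $T_X$ is nef. Does (1.3) hold? When $\rho=1$, is $T_X$ semistable, and does (1.2) hold?*

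Some hypothesis is needed. For $n\ge4$, the bundle $\mathbb P(\mathcal O\oplus\mathcal O(n-1))$ over $\mathbb P^{n-1}$ violates (1.3), and Kanemitsu [Kan21] found Fano manifolds with $\rho=1$ and unstable tangent bundle.

For $\rho=1$, semistability of $T_X$ is known in dimension at most $6$ and in index one, among other cases [PeW95], [Hwa98]. Stability of $V_X$ in index one is proved in [KSC26]. Inequality (1.3) is a long-standing conjecture for $\rho=1$, established for fourfolds in [Hwa03]; the classical general bound is $(n(n+1))^n$, see [Kol96, V.2]. Ran and Clemens [RaC00] used semistability to bound the degree, and Lyu and Zhang [LyZ26] recently proved that anticanonical semistability of $T_X$ implies (1.3). To our knowledge, no part of Question 1.4 had been answered in arbitrary dimension.

We answer it positively, under a weaker hypothesis. For a numerical class of curves $\beta$, put $d(\beta)=-K_X\cdot\beta$, and let $\operatorname{Mor}_\beta$ be the scheme of morphisms $\mathbb P^1\to X$ of class $\beta$. Consider the condition
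$$\dim\{f\in\operatorname{Mor}_\beta\,;\ f(0)=x\}\le d(\beta)\qquad\text{for all }\beta\text{ and all }x\in X.\tag{1.5}$$
It holds when $T_X$ is nef, because the tangent space $H^0(\mathbb P^1,f^*T_X(-1))$ then has dimension $d(\beta)$. Conditions of this kind were studied on hypersurfaces by Harris, Roth and Starr [HRS04].

**1.6. Theorem.** *Let $X$ be a Fano manifold of dimension $n\ge2$ satisfying (1.5), for instance one with nef tangent bundle.*

(a) *Each of $T_X$ and $V_X$ is semistable with respect to some Kähler class. In particular, both are $c_1(X)$-semistable if $\rho=1$.*

(b) *One has $(-K_X)^n\le(n+1)^n$, with equality if and only if $X\simeq\mathbb P^n$.*

(c) *If $V_X$ is semistable for the Kähler class $[\omega]$, then*
$$\big(2(n+1)c_2(X)-n\,c_1(X)^2\big)\cdot[\omega]^{n-2}\ge0,$$
*with equality if and only if $X\simeq\mathbb P^n$. In particular, (1.2) holds if $\rho=1$.*

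The system of Section 2 is modelled on Demailly's approach [Dem21] to the Griffiths conjecture. There one prescribes a determinant of the curvature in order to force positivity, and completes the system by a trace free Hermite-Einstein equation with friction. One then tries to trace any degeneration back to a subsheaf that the positivity hypothesis forbids. For the Griffiths conjecture the last step cannot succeed, in view of the counterexample of Du and Xie [DuX26]. We show that it does succeed for $T_X$ and $V_X$, if the determinant is that of the mean curvature and the Kähler class is treated as an unknown.

Section 2 sets up the system. Section 3, which contains the main new argument, excludes the destabilizing sheaves by means of rational curves. Section 4 derives the inequalities from the resulting metrics.

## 2. Approach via a determinantal equation and a trace free Hermite-Einstein equation

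Let $\omega$ be a Kähler metric on $X$, and let $(E,h)$ be a Hermitian holomorphic vector bundle of rank $r$, with curvature $\Theta_h=i\nabla_h^2$. We write $M_h=\Lambda_\omega\Theta_h$ for the mean curvature, and $\Theta_h^\circ$, $M_h^\circ$ for the trace free parts. The average of $\frac1r\operatorname{tr}M_h$ over $X$ is
$$\mu=\frac{2\pi n\,c_1(E)\cdot[\omega]^{n-1}}{r\,[\omega]^n},\tag{2.1}$$
which we assume to be positive.

The determinant used in [Dem21] is taken on $T_X\otimes E^*$. It can only serve for ample bundles, and $T_X$ is ample only on $\mathbb P^n$ [Mor79]. We therefore contract with $\omega$ first, and look for a metric $h$ and a constant $c>0$ such that
$$(\det M_h)^{1/r}=c,\qquad M_h>0.\tag{2.2}$$
The remaining $r^2-1$ equations are those of Uhlenbeck and Yau, as in [Dem21]. Given a reference metric $H_0$, let $\widetilde h^\circ$ be the endomorphism $H_0^{-1}h$, rescaled to have determinant $1$. For $\varepsilon>0$ we require
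$$M_h^\circ=-\varepsilon\log\widetilde h^\circ.\tag{2.2$^\circ$}$$
The arithmetic-geometric mean inequality gives $c\le\mu$, with equality exactly for Hermite-Einstein metrics. This is the analogue of Demailly's bound for the Monge-Ampère volume. Our aim is to approach equality as $\varepsilon\to0$.

We use the following result of Uhlenbeck-Yau [UhY86], in the form given by Nie-Zhang [NiZ18]. *For a suitable $H_0$, equation $(2.2^\circ)$ has a smooth solution $q_\varepsilon$ for every $\varepsilon\in(0,1]$. Either $M^\circ_{q_\varepsilon}\to0$ uniformly as $\varepsilon\to0$, or $E$ has a subsheaf of strictly larger $\omega$-slope.*

**2.3. Proposition.** *If $E$ is $\omega$-semistable, then for small $\varepsilon$ the system $(2.2,\,2.2^\circ)$ has a smooth solution $(h_\varepsilon,c_\varepsilon)$ such that $M_{h_\varepsilon}\to\mu\operatorname{Id}_E$ uniformly.*

*Proof.* Put $A=M^\circ_{q_\varepsilon}$, and let $a$ be the maximum over $X$ of its operator norm. Then $a\to0$, so we may assume $a<\mu$.

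For $c>0$ there is a unique function $s_c$ with $A+s_c\operatorname{Id}>0$ and $\det(A+s_c\operatorname{Id})=c^r$. It is smooth in $(c,x)$ by the implicit function theorem. Since $\operatorname{tr}A=0$, we have $c\le s_c\le c+a$. Hence the average of $s_c$ equals $\mu$ for some $c=c_\varepsilon\in[\mu-a,\mu]$. For this value we can solve
$$\Lambda_\omega\, i\partial\bar\partial\varphi=s_c-\tfrac1r\operatorname{tr}M_{q_\varepsilon}.$$
Equation $(2.2^\circ)$ is conformally invariant, so $h_\varepsilon=q_\varepsilon e^{-\varphi}$ solves the system. Its mean curvature $A+s_c\operatorname{Id}$ is within $2a$ of $\mu\operatorname{Id}$. $\square$

From now on, $X$ satisfies (1.5), and $E$ is either $T_X$ (with $r=n$) or $V_X$ (with $r=n+1$). In both cases $c_1(E)=c_1(X)$.

Every component of $\operatorname{Mor}_\beta$ has dimension at least $d(\beta)+n$ [Kol96, II.1.2]. By (1.5), it therefore dominates $X$ under $f\mapsto f(0)$. Its general member is then free, meaning that $f^*T_X$ is nef [Kol96, II.3.10]. Thus
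$$\text{every rational curve in }X\text{ deforms to a free rational curve.}\tag{2.4}$$

We now explain how the Kähler class will be chosen. The extremal problem used here is the one studied by Lehmann and Xiao [LeX16].

**2.5. Proposition.** *Suppose that $\alpha\in\overline{NE}(X)$ satisfies $c_1(X)\cdot\alpha=r$ and*
$$c_1(Q)\cdot\alpha\ge\operatorname{rank}Q\quad\text{for every torsion free quotient }Q\text{ of }E.\tag{2.6}$$
*Then $\alpha$ is a positive multiple of $[\omega]^{n-1}$ for some Kähler metric $\omega$, and $E$ is $\omega$-semistable.*

*Proof.* By the cone theorem, $\overline{NE}(X)$ is generated by finitely many rational curves. By (2.4), these meet effective divisors nonnegatively. So every effective divisor is nef, and the nef and pseudoeffective cones coincide.

The nef cone is generated by finitely many nonzero integral classes $D$, which are semiample by the base point free theorem. For such a $D$, choose linearly independent sections $s_0,s_1$ of a multiple $mD$. The twisted form $s_0\,ds_1-s_1\,ds_0$ defines a nonzero map $E\to T_X\to\mathcal O(2mD)$. Applying (2.6) to its image gives $2mD\cdot\alpha\ge1$. Hence $\alpha$ is positive on all nonzero nef classes, and the set $\{D\text{ nef}\,;\ D\cdot\alpha=1\}$ is compact.

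Let $D$ maximize $D^n$ on this set. Then $D^n>0$, so $D$ is big. It lies in the interior of the pseudoeffective cone, and is therefore a Kähler class. The Lagrange condition reads $D^{n-1}=(D^n)\,\alpha$. Finally, $E$ has $\alpha$-slope $1$, so (2.6) is the semistability of $E$. $\square$

## 3. Exclusion of destabilizing sheaves by rational curves

The class $\alpha$ will be a limit of rational curves on which $E$ is almost a sum of line bundles of equal degree.

**3.1. Theorem.** *For every $N\ge1$ there is a morphism $f:\mathbb P^1\to X$ with*
$$f^*E\simeq\bigoplus_{1\le j\le r}\mathcal O(a_j),\qquad a_j\ge N-1,\qquad \sum_j a_j\le rN.$$

We take a curve of least degree that interpolates $N$ general data, and apply Mori's rigidity argument [Mor79] at one additional point. For $E=T_X$ on a homogeneous space, the statement is related to the nonvanishing of quantum products proved by Fulton and Woodward [FuW04]. Breaking off a rational tail from a stable map is also the mechanism of [JLR25].

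Fix distinct points $p_0,p_1,\ldots,p_N\in\mathbb C\subset\mathbb P^1$. Put $L=K_X^{-1}$, and let $L^\times$ be the complement of the zero section, so that $V_X=T_{L^\times}/\mathbb C^*$. For $f\in\operatorname{Mor}_\beta$, the line bundle $f^*L$ has a section $\sigma_f$ with divisor $d(\beta)[\infty]$, unique up to a scalar. We define $\Psi_\beta:\operatorname{Mor}_\beta\to W$ by
$$\begin{aligned}
&W=X^N,&&\Psi_\beta(f)=\big(f(p_1),\ldots,f(p_N)\big)&&\text{if }E=T_X,\\
&W=(L^\times)^N/\mathbb C^*,&&\Psi_\beta(f)=\big[\sigma_f(p_1),\ldots,\sigma_f(p_N)\big]&&\text{if }E=V_X,
\end{aligned}$$
where $\mathbb C^*$ acts diagonally. In both cases $\dim W\le rN$.

Let $\tau$ be the identity of $W$ in the first case. In the second, let $\tau$ be the automorphism that multiplies the $i$-th entry by $p_i-p_0$.

**3.2. Lemma.** *The map $\Psi_\beta$ is dominant if and only if $H^1(\mathbb P^1,f^*E(-N))=0$ for some $f\in\operatorname{Mor}_\beta$. Such classes $\beta$ exist.*

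*Proof.* At a free curve $f$, the scheme $\operatorname{Mor}_\beta$ is smooth and $H^1(f^*E)=0$. If $E=T_X$, the differential of $\Psi_\beta$ is the evaluation map
$$H^0(\mathbb P^1,f^*E)\to\bigoplus_{1\le i\le N}E_{f(p_i)}.$$
If $E=V_X$, a pair $(f,\sigma_f)$ is the same as a $\mathbb C^*$-equivariant map $\mathcal O(d(\beta))^\times\to L^\times$ covering $f$. Its first order deformations form $H^0(f^*V_X)$. The same evaluation map is then the differential of $(f,\sigma_f)\mapsto(\sigma_f(p_i))_i\in(L^\times)^N$.

In both cases, $\Psi_\beta$ is a submersion at a free $f$ exactly when $H^1(f^*E(-N))=0$. This vanishing implies freeness, and general members of components of $\operatorname{Mor}_\beta$ are free. The equivalence follows by generic smoothness.

A Fano manifold contains a curve $f:\mathbb P^1\to X$ with $f^*T_X$ ample [Kol96, V.2.13 and IV.3.9]. Then $f^*V_X$ is nef. A trivial quotient of $f^*V_X$ would split the pull-back of (1.1), hence also the Atiyah sequence of $f^*L$. This is impossible because $\deg f^*L\ne0$. So $f^*E$ is ample in both cases, and it suffices to compose $f$ with a cover of degree $N$. $\square$

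To take limits we use stable maps [FuP97]. A *comb* of class $\beta$ is a genus zero stable map
$$(f,\pi):(C,y_1,\ldots,y_N)\to X\times\mathbb P^1$$
of class $(\beta,1)$ with $\pi(y_i)=p_i$. Combs form a proper moduli stack, in which $\operatorname{Mor}_\beta$ is the locus of irreducible domains.

One component $C_0$, the *handle*, is identified with $\mathbb P^1$ by $\pi$. The connected components of $\overline{C\setminus C_0}$ are the *teeth*. Each tooth lies over one point of $\mathbb P^1$, so it carries at most one marked point. For a node $\nu$, let $d_\nu$ be the $L$-degree of the subtree that $\nu$ separates from the handle. Stability gives $d_\nu>0$.

Let $S$ be a local analytic chart of the moduli stack, centred at a comb with $k$ nodes. Near a node $\nu$, the universal curve has an equation $uv=t_\nu$, where $t_\nu$ is a function on $S$.

**3.3. Lemma.** *The image under $t=(t_\nu):S\to\mathbb C^k$ of any neighbourhood of the centre contains a neighbourhood of $0$. In particular, every comb is a limit of points of $\operatorname{Mor}_\beta$.*

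*Proof.* Write $d=d(\beta)$. The space of $N$-pointed stable maps to $X\times\mathbb P^1$ has expected dimension $d+n+N$, and this is a lower bound for the dimension of each of its local branches (cf. [Kol96, II.1.7]). Imposing the $N$ conditions $\pi(y_i)=p_i$, we see that all components of $S$ have dimension at least $d+n$.

We next count the combs in $t^{-1}(0)$, adding one component at a time, starting from the handle. By (1.5), a handle of degree $d_0$ depends on at most $d_0+n$ parameters. Each further component, of degree $d'$, requires one parameter for its attaching point on the preceding component. By (1.5) again, it requires at most $d'$ parameters for the map. A marked point on a tooth adds one parameter, but also fixes the point where that tooth meets the handle.

The total is at most $d+n+k$. Each of the $k$ components other than the handle has a two-dimensional group of reparametrizations fixing its attaching point, and the product of these groups acts with finite stabilizers. Hence $\dim t^{-1}(0)\le d+n-k$.

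It follows that $S$ has pure dimension $d+n$. We can complete $t$ by $d+n-k$ functions to a finite map of germs $S\to\mathbb C^{d+n}$, and such a map is surjective. $\square$

We call $w\in W$ a *limit value* at a comb $C$ if there is a sequence $f_j\in\operatorname{Mor}_\beta$ converging to $C$ with $\Psi_\beta(f_j)\to w$.

**3.4. Lemma.** *Suppose that $C$ has a tooth of degree $d'$ over $p_0$, and let $C'$ be the comb obtained by deleting this tooth. If $w$ is a limit value at $C$, then $\tau^{d'}(w)$ is a limit value at $C'$.*

*Proof.* The deleted tooth carries no marked point, so $C'$ is indeed a comb. If $E=T_X$, Lemma 3.3 shows that the limit value at either comb is $(f(y_i))_i$, and we are done.

Let $E=V_X$. We compute the limit values at an arbitrary comb of degree $d$. For each node $\nu$, define a Cartier divisor $D_\nu$ on the universal curve over $S$ as follows. Near $\nu$ its equation is $u$, where $\{u=0\}$ is the branch on the side away from the handle. Its equation is $t_\nu$ along the rest of the subtree cut off by $\nu$, and $1$ elsewhere.

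On the central fibre, $\mathcal O(D_\nu)$ has degree $1$ on the component through $\nu$ nearer to the handle. It has degree $-1$ on the other component through $\nu$, and degree $0$ on all the rest. Therefore
$$f^*L\otimes\pi^*\mathcal O(-d)\otimes\mathcal O\Big(\sum_\nu d_\nu D_\nu\Big)$$
has degree $0$ on every component. As the curve has genus zero, this line bundle is trivial after shrinking $S$.

A trivialization gives a meromorphic section $\sigma$ of $f^*L$ with divisor $d\,\pi^*[\infty]-\sum d_\nu D_\nu$. On smooth fibres it is the section $\sigma_f$. At the marked points we get
$$\sigma(y_i)=e_i\prod_{\nu\in P_i}t_\nu^{-d_\nu}.\tag{3.5}$$
Here $e_i$ is a nowhere vanishing section over $S$ of the pull-back of $L$ by $f(y_i)$, and $P_i$ is the set of nodes between the handle and $y_i$. The sets $P_i$ are pairwise disjoint. There are three cases.

(i) *Some marked points lie on the handle and some on teeth.* By (3.5), some entries remain bounded and others tend to infinity. There is no limit value in $W$.

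(ii) *All marked points lie on teeth.* Let $\lambda_1,\ldots,\lambda_N\in\mathbb C^*$ be arbitrary. By Lemma 3.3, we can approach the centre of $S$ through points where all $t_\nu$ are nonzero and $\prod_{\nu\in P_i}t_\nu^{d_\nu}=s/\lambda_i$, with $s\to0$. Then $s\,\sigma(y_i)\to\lambda_ie_i(0)$. So the limit values are all the points of the fibre of $W\to X^N$ over $(f(y_i))_i$.

(iii) *All marked points lie on the handle.* By (3.5) and Lemma 3.3, there is exactly one limit value, namely $[\sigma_0(p_1),\ldots,\sigma_0(p_N)]$ with $\sigma_0=\sigma|_{C_0}$. The divisor of $\sigma_0$ is $d[\infty]-\sum_j d_j[z_j]$, where the teeth are attached at the points $z_j$ and have degrees $d_j$.

The combs $C$ and $C'$ fall under the same case, which is not (i). In case (ii) the claim holds because $\tau$ preserves the fibres of $W\to X^N$. In case (iii), deleting the tooth replaces $\sigma_0$ by $(z-p_0)^{d'}\sigma_0$, and hence $w$ by $\tau^{d'}(w)$. $\square$

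*Proof of Theorem 3.1.* Choose $\beta$ with $\Psi_\beta$ dominant and $d=d(\beta)$ minimal. By Lemma 3.2 it suffices to show that $d\le rN$. Assume that $d>rN$.

Only finitely many classes $\beta'$ with $d(\beta')<d$ are represented by morphisms. By minimality,
$$Z=\bigcup_{d(\beta')<d}\tau^{d(\beta')-d}\big(\overline{\operatorname{Im}\Psi_{\beta'}}\big)$$
is a proper algebraic subset of $W$. Choose $f_0\in\operatorname{Mor}_\beta$ with $w=\Psi_\beta(f_0)\notin Z$.

The dimension of $\operatorname{Mor}_\beta$ at $f_0$ is at least $d+n>\dim W+n$. Hence there is an irreducible curve in $\operatorname{Mor}_\beta$ through $f_0$ along which both $\Psi_\beta(f)$ and $f(p_0)$ are constant. After a finite base change, it extends to a family of combs over a smooth projective curve $\Gamma$. Only finitely many members are reducible.

Suppose that no member has a tooth over $p_0$. Then the family defines a morphism $\Gamma\times U\to X$, for some Zariski neighbourhood $U$ of $p_0$, and this morphism contracts $\Gamma\times\{p_0\}$. By the rigidity lemma, it factors through $U$. This is absurd, since the maps in the family vary.

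So some member $C$ has a tooth over $p_0$, of degree $d'>0$, and $w$ is a limit value at $C$. By Lemma 3.4, $\tau^{d'}(w)$ lies in $\overline{\operatorname{Im}\Psi_{\beta'}}$ for a class with $d(\beta')=d-d'$. This contradicts $w\notin Z$. $\square$

*Proof of Theorem 1.6* (a). Let $\beta_N$ be the class of the curve given by Theorem 3.1. Then $r(N-1)\le d(\beta_N)\le rN$. As $-K_X$ is ample, a subsequence of $\beta_N/N$ converges to a class $\alpha\in\overline{NE}(X)$ with $c_1(X)\cdot\alpha=r$.

A torsion free quotient $Q$ of $E$ is locally free outside a set of codimension at least $2$. A general deformation $f$ of our free curve avoids this set [Kol96, II.3.7], and still satisfies $H^1(f^*E(-N))=0$. Thus $f^*Q$ is a quotient of a sum of line bundles of degree at least $N-1$, and
$$c_1(Q)\cdot\beta_N\ge(N-1)\operatorname{rank}Q.$$
In the limit we obtain (2.6), and Proposition 2.5 applies. $\square$

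Combining this with Proposition 2.3, we have proved the following.

**3.6. Corollary.** *For $E=T_X$ and for $E=V_X$, there is a Kähler metric $\omega$ such that the system $(2.2,\,2.2^\circ)$ is solvable for all small $\varepsilon$, with $M_{h_\varepsilon}\to\mu\operatorname{Id}_E$ uniformly.*

## 4. Volume and Chern number inequalities

Both equality cases rest on the theorem of Cho, Miyaoka and Shepherd-Barron [CMS02]: *a Fano $n$-fold on which all rational curves have anticanonical degree at least $n+1$ is $\mathbb P^n$.*

The jet argument that follows is due to Datar-Seshadri [DaS26] and Lyu-Zhang [LyZ26]. We give it in full because our Kähler class need not be $c_1(X)$.

*Proof of Theorem 1.6* (b). Take the metrics $h_\varepsilon$ of Corollary 3.6 on $T_X$. They induce on $(\Omega^1_X)^{\otimes\ell}\otimes L^k$ metrics whose mean curvature tends to $(nk-\ell)\mu\operatorname{Id}$. A bundle with negative definite mean curvature has no nonzero section [Kob87, III.1]. Therefore
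$$H^0\big(X,(\Omega^1_X)^{\otimes\ell}\otimes L^k\big)\ne0\quad\Longrightarrow\quad\ell\le nk.\tag{4.1}$$

Fix $m\ge1$ and put $R=h^0(X,L^m)$. Let $\mathcal K_j\subset H^0(X,L^m)\otimes\mathcal O_X$ be the kernel of the map to jets of order $j-1$, with $\mathcal K_0$ the whole sheaf. Then $\mathcal K_j/\mathcal K_{j+1}$ is a subsheaf of $S^j\Omega_X^1\otimes L^m$, of some rank $g_j$. The product of the determinants of these quotients is trivial. We obtain, outside codimension $2$ and hence everywhere, a nonzero section of
$$\bigotimes_j\Lambda^{g_j}\big(S^j\Omega_X^1\otimes L^m\big)\subset(\Omega_X^1)^{\otimes\ell}\otimes L^{mR},\qquad\ell=\sum_j j\,g_j.$$
Let $x$ be a very general point. Then $\ell=\sum_{j\ge1}h^0(L^m\otimes\mathfrak m_x^j)$ for every $m$, and (4.1) gives
$$\sum_{j\ge1}h^0(X,L^m\otimes\mathfrak m_x^j)\le nm\,h^0(X,L^m).\tag{4.2}$$

Let $F$ be the exceptional divisor of the blow-up of $x$, and put $v(t)=\operatorname{vol}(L-tF)$. Divide (4.2) by $m^{n+1}/n!$ and apply Fatou's lemma. This yields
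$$\int_0^\infty v(t)\,dt\le n\,(L^n).$$
On the other hand, counting jets at $x$ gives $v(t)\ge(L^n)-t^n$. With $t_0=(L^n)^{1/n}$, we find
$$n\,(L^n)\ge\int_0^{t_0}\big((L^n)-t^n\big)\,dt=\frac n{n+1}\,t_0\,(L^n).$$
Hence $t_0\le n+1$.

If equality holds, then $v(t)=(L^n)-t^n$ on $[0,n+1]$. By [Fuj18, Theorem 2.3], the largest interval $[0,t]$ on which this identity holds ends at the Seshadri constant of $L$ at $x$. So every curve through $x$ has degree at least $n+1$. By (2.4), every rational curve deforms to one through $x$. Thus $X\simeq\mathbb P^n$. The converse is clear. $\square$

*Proof of Theorem 1.6* (c). Take the metrics $h_\varepsilon$ of Proposition 2.3 on $V_X$, which has the same Chern classes as $T_X$. The Chern-Weil formula [Kob87, IV.4] gives
$$\big(2(n+1)c_2-n\,c_1^2\big)\cdot[\omega]^{n-2}=C_n\int_X\big(|\Theta^\circ_{h_\varepsilon}|^2-|M^\circ_{h_\varepsilon}|^2\big)\,\omega^n,\qquad C_n>0.\tag{4.3}$$
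Since $M^\circ_{h_\varepsilon}\to0$ uniformly, the left hand side is nonnegative. It vanishes on $\mathbb P^n$.

Suppose conversely that it vanishes. Then $\Theta^\circ_{h_\varepsilon}\to0$ in $L^2$. Let $d$ be the degree of a rational curve in $X$. By (2.4) and [Kol96, II.3.5.4], there is a family $(f_b)_{b\in B}$ of rational curves of degree $d$, parametrized by a ball, whose evaluation map $\mathbb P^1\times B\to X$ is a submersion. After shrinking $B$, we get
$$\int_B\int_{\mathbb P^1}|f_b^*\Theta^\circ_{h_\varepsilon}|\le C\,\|\Theta^\circ_{h_\varepsilon}\|_{L^1(X)}\longrightarrow0.\tag{4.4}$$

If $n+1$ does not divide $d$, each $f_b^*V_X$ has a line subbundle of degree at least $(d+1)/(n+1)$. Curvature decreases in holomorphic subbundles, so
$$2\pi\,\frac{d+1}{n+1}\le2\pi\,\frac d{n+1}+\int_{\mathbb P^1}|f_b^*\Theta^\circ_{h_\varepsilon}|\qquad\text{for all }b\text{ and }\varepsilon.$$
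This contradicts (4.4). Hence all rational curves have degree at least $n+1$, and $X\simeq\mathbb P^n$. $\square$

**4.5. Remarks.** (a) Theorem 1.6 also says something about arbitrary Fano manifolds. Suppose that $(-K_X)^n>(n+1)^n$, or that $\rho=1$ and $T_X$ is not semistable. Then the rational curves of some class through some point of $X$ form a family of larger than expected dimension.

(b) Assume (1.5) and $\rho=1$. If the index of $X$ is prime to $n$, no subsheaf of rank strictly between $0$ and $n$ can have the same slope as $T_X$. Then $T_X$ is stable, and it carries an exact Hermite-Einstein metric by [UhY86]. We have not proved stability in general.

(c) For $\rho>1$, we do not know whether $c_1(X)$ is always among the Kähler classes allowed in Theorem 1.6 (a). Our argument does not produce a Kähler-Einstein metric, and it does not settle the Campana-Peternell conjecture itself.
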